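\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Orthogonal Latin squares of almost every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N(n)$ be the largest number of mutually orthogonal Latin squares of
order $n$. We show that $N(n)\ge n^{1/3}/(\log n)^{O(1)}$ for all $n$
outside a set of asymptotic density $0$, and that $N(q^2+q)\ge q-1$ for
every odd prime $q$. In particular, $N(n)>\sqrt n-2$ for infinitely many
$n\equiv2\pmod4$.
\end{abstract}

\maketitle

\section{Introduction}

Two Latin squares of order $n$ are said to be orthogonal if, when one is
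laid over the other, the $n^2$ ordered pairs of entries are all different.
For $n\ge2$, let $N(n)$ denote the size of the largest family of mutually
orthogonal Latin squares of order $n$. Equivalently, $N(n)\ge k-2$ if and
only if there is an array with $k$ columns, on $n$ symbols, in which any two
columns display each ordered pair of symbols exactly once.

One has $N(n)\le n-1$, with equality when $n$ is a prime power. By the
product construction of MacNeish \cite{Mac}, $N(n)+1$ is at least the
smallest prime power in the factorization of $n$, but for most $n$ this is a
very weak bound. Euler conjectured that $N(n)=1$ when $n\equiv2\pmod4$, and
Bose, Shrikhande, and Parker \cite{BSP} disproved this for all such $n>6$.
Chowla, Erd\H os, and Straus \cite{CES} then used Brun's sieve to show that
$N(n)\gg n^{1/91}$. After several improvements the exponent was raised to
$1/17$ by Wilson \cite{W1} and to $1/14.8$ by Beth \cite{B}, whose bound is
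the best that we know of in print. Erd\H os \cite{E} asked whether
$N(n)\gg n^{1/2}$.

In this paper we prove that for each fixed $A>0$,
\[
N(n)\ge\frac{n^{1/3}}{(\log n)^{8A+100}}
\]
for all but $O(x/(\log x)^A)$ integers $n\le x$. This falls short of
answering the question of Erd\H os: the exponent is $1/3$, and there is an
exceptional set. We do reach the exponent $1/2$ for an infinite family of
the orders considered by Euler, since we also prove that
\[
N(q^2+q)\ge q-1
\]
for each odd prime $q$. For instance, $N(132)\ge10$ and $N(182)\ge12$.

Both results rest on a very simple identity. Write $[i<y]$ for $1$ if $i<y$
and for $0$ otherwise. If $i,j$ are distinct members of $\{1,\dots,k\}$,
then
\begin{equation}\label{eq:rank}
y\longmapsto y-[i<y]-[j<y]
\end{equation}
is a bijection from $\{1,\dots,k\}\setminus\{i,j\}$ to $\{1,\dots,k-2\}$,
since it sends $y$ to its rank. The point is that this rank is the sum of a
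function of $(i,y)$ and the same function of $(j,y)$. We use this to adjoin
either $q$ or $q-1$ new symbols to an array on $q^2$ symbols. As $q$ and
$q-1$ are coprime, a product construction then lets us adjoin any number of
symbols in a wide range.

The framework for these constructions is classical. Our arrays with blanks
are incomplete transversal designs (see \cite{CD}), the array in Lemma
\ref{lem:parabola} is developed from a quasi-difference matrix in the manner
of Wilson \cite{W2}, and Lemma \ref{lem:product} is a form of the weighting
construction of Wilson \cite{W1} and of Brouwer and van Rees \cite{BR}. The
analytic part uses standard tools from the study of Goldbach's problem and
of almost all short intervals, including Heath-Brown's approximation to the
primes by Ramanujan sums \cite{HB}.

\section{Preliminary results}

Throughout, $k\ge3$ is an integer, and the letters $p,q,\ell$ denote primes.
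We consider arrays with $k$ columns in which a row is either
\emph{complete} or has exactly one blank entry. A \emph{parallel class} is a
set of rows, all complete or all blank in the same column, which contains
each symbol exactly once in each column where it is not blank.

\begin{definition}
A \emph{$(k,m,h)$-array} is such an array on $m$ symbols with the following
properties.
\begin{enumerate}
\item Any two columns display each ordered pair of symbols exactly once.
\item For each column, the rows that are blank in that column can be
partitioned into exactly $h$ parallel classes.
\end{enumerate}
\end{definition}

Thus $N(n)\ge k-2$ if and only if there is a $(k,n,0)$-array. We refer to
$h$ as the size of the \emph{hole}.

\begin{lemma}\label{lem:fill}
If there are a $(k,m,h)$-array and a $(k,h,0)$-array, then $N(m+h)\ge k-2$.
\end{lemma}

\begin{proof}
Take the two sets of symbols to be disjoint. For each column of the first
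array, match its $h$ blank parallel classes with the $h$ new symbols, and
fill in the blanks accordingly. Each pair made of a new symbol and an old
one now occurs once in any two columns, in either order. No row has two new
symbols, so it remains only to append the rows of the second array.
\end{proof}

\begin{lemma}\label{lem:affine}
Let $p\ge k$ and $\eta\in\{0,1\}$. There is a $(k,p-\eta,\eta)$-array whose
complete rows can be partitioned into at least $p-k$ parallel classes.
\end{lemma}

\begin{proof}
For $\eta=0$, the rows are $(a+bi)_{1\le i\le k}$ with $a,b\in\F_p$, and
each $b$ gives a parallel class. For $\eta=1$, discard the zero row and
treat $0$ as a blank. The rows are then $(a(i-b))_{i}$ with $a\ne0$,
together with the nonzero constant rows. Each $b$ gives a parallel class,
which is blank in column $b$ if $b\in\{1,\dots,k\}$ and is complete
otherwise. The constant rows form one more complete class.
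\end{proof}

\begin{lemma}\label{lem:product}
Let $q\ge k$. Suppose there is a $(k,t,\eta)$-array whose complete rows are
partitioned into parallel classes $C_1,\dots,C_c$, and that for each
$\nu\le c$ there is a $(k,q^2,h_\nu)$-array $B_\nu$. Then there is a
$(k,\,q^2t,\,\eta q^2+h_1+\dots+h_c)$-array.
\end{lemma}

\begin{proof}
Let each $B_\nu$ have symbol set $\F_q^2$. Let $B_0$ be the
$(k,q^2,0)$-array with rows $(\beta+i\gamma)_i$, where
$\beta,\gamma\in\F_q^2$. It splits into $q^2$ parallel classes according to
the value of $\gamma$.

For a row $\rho$ of the first array, let $\sigma$ run over the rows of
$B_\nu$ if $\rho\in C_\nu$, and over the rows of $B_0$ if $\rho$ has a
blank. Form the row with entries $(\rho_i,\sigma_i)$, where an entry is
blank if either coordinate is blank. No row receives two blanks. Symbols
prescribed in two columns determine first $\rho$ and then $\sigma$, so
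property (1) holds.

Now fix a column. Combining $C_\nu$ with one of the $h_\nu$ classes of
$B_\nu$ that are blank in this column gives a parallel class. So does
combining one of the $\eta$ classes of the first array that are blank in
this column with one of the $q^2$ classes of $B_0$. These classes partition
the rows that are blank in the column, which is property (2).
\end{proof}

In the next two sections we construct the arrays $B_\nu$, first with holes
of size $Jq$ and then with holes of size $J(q-1)$. This gives a lower bound
for $N(n)$ whenever $n=q^2(p-\eta)+u$, with $p,q,u$ primes of suitable
sizes. We then show that almost all $n$ have this form.

\section{Orders of the form $q^2+q$}

\begin{theorem}\label{th:pronic}
For every odd prime $q$ we have $N(q^2+q)\ge q-1$.
\end{theorem}

We begin by putting \eqref{eq:rank} in the form that we shall use.

\begin{lemma}\label{lem:sums}
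Let $q$ be an odd prime and let $J\ge0$ be an integer with $J(k-2)\le q$.
There is a list $\Gamma$ of rows $g=(g_1,\dots,g_k)$ over $\F_q$, each with
at most one blank, such that
\begin{enumerate}
\item[(a)] each column is blank in exactly $J$ rows;
\item[(b)] for $i\ne j$, as $g$ runs over the rows that are blank in neither
column $i$ nor column $j$, the sum $g_i+g_j$ takes each value in $\F_q$
exactly once;
\item[(c)] $g_j-g_i\in\{0,1\}$ whenever $i<j$ and neither entry is blank.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le s<J$ and $1\le y\le k$, take the row that is blank in column $y$
and has
\[
g_i=\tfrac12\bigl(s(k-2)+y\bigr)-[i<y]\qquad(i\ne y).
\]
By \eqref{eq:rank}, for each pair $i\ne j$ these rows give the sums
$1,2,\dots,J(k-2)$, once each. For each integer $v$ with $J(k-2)<v\le q$,
take also the complete row whose entries are all $v/2$. This gives (b), and
(a) and (c) are clear.
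\end{proof}

\begin{lemma}\label{lem:trace}
Let $q$ be an odd prime, $k\le q+1$, and $0\le J(k-2)\le q$. Then there is a
$(k,q^2,Jq)$-array.
\end{lemma}

\begin{proof}
Choose $a_1,\dots,a_k\in\F_q^2$, any two of which are linearly independent.
For each $g\in\Gamma$ and each $2\times2$ matrix $Z$ over $\F_q$ with trace
$0$, form the row with entries
\[
Za_i+g_ia_i\in\F_q^2,
\]
where the entry is blank if $g_i$ is blank.

Let $i\ne j$ and $c_i,c_j\in\F_q^2$, and let $M$ be the unique matrix with
$Ma_i=c_i$ and $Ma_j=c_j$. The row $(g,Z)$ has $c_i,c_j$ in columns $i,j$ if
and only if $g_i,g_j$ are not blank and
\[
(M-Z)a_i=g_ia_i,\qquad (M-Z)a_j=g_ja_j.
\]
Given $g$, these equations determine a matrix $Z$, and its trace is
$\tr M-g_i-g_j$. By (b), this trace vanishes for exactly one $g$. So
property (1) holds.

Let $\theta$ be a nonsquare in $\F_q$, and let $W$ be the space of matrices
\[
\begin{pmatrix}\alpha&\theta\beta\\-\beta&-\alpha\end{pmatrix},
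\qquad\alpha,\beta\in\F_q.
\]
The determinant is $\theta\beta^2-\alpha^2$, so every nonzero member of $W$
is invertible. Hence $Z\mapsto Za_i$ is a bijection from any coset of $W$ to
$\F_q^2$. The matrices of trace $0$ form $q$ cosets of $W$, so the rows
belonging to a given $g$ split into $q$ parallel classes. Property (2) now
follows from (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pronic}]
Lemma \ref{lem:trace} with $k=q+1$ and $J=1$ gives a $(q+1,q^2,q)$-array.
Since $N(q)=q-1$, there is a $(q+1,q,0)$-array, and Lemma \ref{lem:fill}
applies.
\end{proof}

Taking $q\equiv1\pmod4$, we obtain the following.

\begin{corollary}
There are infinitely many $n\equiv2\pmod4$ with $N(n)>\sqrt n-2$.
\end{corollary}

\section{Holes of arbitrary size}

\begin{theorem}\label{th:hole}
Let $p,q$ be primes with $q\ge2k$, let $\eta\in\{0,1\}$, and let $u$ be an
integer with
\[
2q^2\le u\le\frac{pq^2}{16k}.
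\]
Then there is a $(k,\,q^2(p-\eta),\,u)$-array.
\end{theorem}

To get away from multiples of $q$ we need a second way of realizing the sums
in Lemma \ref{lem:sums}. It comes from the fact that the chord of a parabola
joining $(w,w^2)$ to $(w',w'^2)$ has slope $w+w'$.

\begin{lemma}\label{lem:parabola}
Let $q\ge2k$ be prime and let $0\le J(k-2)\le q$. Then there is a
$(k,q^2,J(q-1))$-array.
\end{lemma}

\begin{proof}
For $g\in\Gamma$ put $w_i=2i+g_i$. If $i<j$ and neither entry is blank, then
by (c) the difference $w_j-w_i$ is $2(j-i)$ or $2(j-i)+1$. Since $q\ge2k$,
it is not $0$ in $\F_q$.

We take rows of two kinds. For $g\in\Gamma$, $\beta\in\F_q^2$, and
$\lambda\in\F_q^*$, take the row with entries
\[
\beta+\lambda(w_i,w_i^2),
\]
blank where $g$ is blank. For $\beta\in\F_q^2$ and $\lambda\in\F_q$, take
the complete row with entries $\beta+(0,\lambda i)$.

Because $\beta$ is arbitrary, property (1) will follow if the rows with
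$\beta=0$ give each vector exactly once as the difference of the entries in
columns $j$ and $i$. The rows of the second kind give each vector with first
coordinate $0$ once. A row of the first kind gives
\[
\lambda(w_j-w_i)\,\bigl(1,\ 2i+2j+g_i+g_j\bigr).
\]
A vector with nonzero first coordinate occurs once in this form, since its
slope determines $g$, by (b), and its first coordinate then determines
$\lambda$.

Finally, the rows of the first kind with given $g$ and $\lambda$ form a
parallel class. So (a) gives property (2) with $h=J(q-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hole}]
Note that the hypothesis on $u$ forces $p\ge32k$. Let $b$ be the least
nonnegative residue of $-u$ modulo $q$. Since $u-\eta q^2\ge q^2>b(q-1)$, we
have
\[
u-\eta q^2=aq+b(q-1)
\]
for some integer $a\ge0$. Put $J=\lfloor q/k\rfloor$, so that $J\ge q/(2k)$
and
\[
a+b\le\frac{u}{q-1}\le\frac{pq}{8k}\le\frac{pJ}4.
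\]
Split each of $a$ and $b$ into as few parts of size at most $J$ as possible.
The total number of parts is at most $p/4+2\le p-k$.

We apply Lemma \ref{lem:product} to the array of Lemma \ref{lem:affine},
assigning a different complete class to each part. For a part $j$ of $a$ we
use the $(k,q^2,jq)$-array of Lemma \ref{lem:trace}, and for a part $j$ of
$b$ we use the $(k,q^2,j(q-1))$-array of Lemma \ref{lem:parabola}. For the
other classes we use a $(k,q^2,0)$-array. The resulting hole has size
$\eta q^2+aq+b(q-1)=u$.
\end{proof}

When $u$ is prime we have $N(u)=u-1\ge k-2$, and so Lemma \ref{lem:fill}
lets us fill the hole.

\begin{corollary}\label{cor:hole}
Under the hypotheses of Theorem \ref{th:hole}, if $u$ is prime, then
$N\bigl(q^2(p-\eta)+u\bigr)\ge k-2$.
\end{corollary}

\section{Almost all orders}

\begin{theorem}\label{th:main}
Let $A>0$. The number of integers $n$ with $2\le n\le x$ and
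\[
N(n)<\frac{n^{1/3}}{(\log n)^{8A+100}}
\]
is $O_A(x/(\log x)^A)$.
\end{theorem}

In this section $x$ is large and implied constants may depend on $A$. We set
\[
L=\log x,\qquad Q=x^{1/3},\qquad R=L^{2A+24},\qquad \Delta=R^4,\qquad
H=\Delta Q^2.
\]
Unless something else is indicated, $p$ and $q$ run over the primes with
\[
Q/5<p\le3Q,\qquad Q<q\le2Q.
\]
We fix $\eta\in\{0,1\}$. The theorem will be deduced from the following
result.

\begin{proposition}\label{prop:rep}
All but $O(xL^{-A})$ of the integers $n\in(x,2x]$ with $n\equiv\eta\pmod2$
can be written as $n=q^2(p-\eta)+u$ with $u$ a prime in $(H,2H]$.
\end{proposition}

Let $\vartheta(u)$ be $\log u$ if $u$ is prime and $0$ otherwise. Write
$e(\alpha)=e^{2\pi i\alpha}$, let $c_r(u)$ be Ramanujan's sum, and put
\[
\Lambda_R(u)=\sum_{r\le R}\frac{\mu(r)}{\varphi(r)}c_r(u).
\]
Let $f(u)=\vartheta(u)-\Lambda_R(u)$ for $H<u\le2H$, let $f(u)=0$ otherwise,
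and let $F(\alpha)=\sum_uf(u)e(\alpha u)$.

\begin{lemma}\label{lem:model}
We have $\sum_uf(u)^2\ll HL$, and $F(\alpha)\ll HL^4R^{-1/2}$ uniformly in
$\alpha$.
\end{lemma}

\begin{proof}
By the orthogonality of Ramanujan sums over a common period,
\[
\sum_{H<u\le2H}\Lambda_R(u)^2
=H\sum_{r\le R}\frac{\mu(r)^2}{\varphi(r)}+O(R^6)\ll HL.
\]
With Chebyshev's estimate, this gives the first assertion.

Let $U(\alpha)$ and $V(\alpha)$ be the sums of $\vartheta(u)e(\alpha u)$ and
of $e(\alpha u)$, respectively, over $H<u\le2H$. Then
\begin{equation}\label{eq:F}
F(\alpha)=U(\alpha)-\sum_{r\le R}\frac{\mu(r)}{\varphi(r)}
\sum_{\substack{a\bmod r\\(a,r)=1}}V\Bigl(\alpha-\frac ar\Bigr).
\end{equation}
The fractions here are at least $R^{-2}$ apart modulo $1$, and
$V(\beta)\ll\|\beta\|^{-1}$. So those other than a nearest one to $\alpha$,
say $a/r$, contribute $O(R^3)$ in all.

If $\|\alpha-a/r\|\le R/H$, the Siegel--Walfisz theorem gives
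\[
U(\alpha)=\frac{\mu(r)}{\varphi(r)}V\Bigl(\alpha-\frac ar\Bigr)
+O\bigl(He^{-c\sqrt L}\bigr)
\]
for some $c>0$ (see \cite[Ch.~26]{D}), and we are done. Otherwise the
nearest fraction contributes $O(H/R)$ to \eqref{eq:F}. Further, by
Dirichlet's theorem there is then a reduced fraction $a'/r'$ with
$R<r'\le H/R$ and $|\alpha-a'/r'|\le1/r'^2$. Vinogradov's estimate
\cite[Ch.~25]{D} now gives
\[
U(\alpha)\ll\bigl(Hr'^{-1/2}+H^{4/5}+(Hr')^{1/2}\bigr)L^4\ll HL^4R^{-1/2}.
\qedhere
\]
\end{proof}

Next we show that for most $n$, little is lost in replacing the prime $u$
with the weight $\Lambda_R$. Let
\[
D(n)=\sum_{p,q}(\log p)(\log q)\,f\bigl(n-q^2(p-\eta)\bigr).
\]

\begin{lemma}\label{lem:variance}
We have $\sum_nD(n)^2\ll x(H/Q)^2L^{-A}$.
\end{lemma}

\begin{proof}
By Parseval's identity the sum is $\int_0^1|S(\alpha)F(\alpha)|^2\,d\alpha$,
where
\[
S(\alpha)=\sum_{p,q}(\log p)(\log q)\,e\bigl(\alpha q^2(p-\eta)\bigr).
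\]
Applying Cauchy's inequality in $p$, and then letting $t=p-\eta$ run over
all positive integers up to $3Q$, we have
\[
|S(\alpha)|^2\ll QL\sum_{1\le t\le3Q}
\Bigl|\sum_q(\log q)\,e(\alpha q^2t)\Bigr|^2.
\]
Put $C(h)=\sum_uf(u)f(u+h)=\int_0^1|F(\alpha)|^2e(\alpha h)\,d\alpha$. It
follows that
\[
\sum_nD(n)^2\ll QL^3\sum_{1\le t\le3Q}\sum_{q,q'}
\bigl|C\bigl(t(q^2-q'^2)\bigr)\bigr|.
\]

The terms with $q=q'$ contribute $O(Q^2C(0))=O(H^2L/\Delta)$ to the multiple
sum. A nonzero integer $h$ has at most $d_3(|h|)$ representations as
$t(q-q')(q+q')$, where $d_3$ counts ordered factorizations into three
factors, and $C(h)=0$ for $|h|\ge H$. We have
$\sum_{h\le H}d_3(h)^2\ll HL^8$, and by Lemma \ref{lem:model},
\[
\sum_hC(h)^2=\int_0^1|F(\alpha)|^4\,d\alpha\ll H^3L^9/R.
\]
So by Cauchy's inequality, the terms with $q\ne q'$ contribute
$O(H^2L^9R^{-1/2})$. Thus $\sum_nD(n)^2\ll QH^2L^{12}R^{-1/2}$, which is the
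assertion.
\end{proof}

To handle the weight $\Lambda_R$ we need to know how the numbers
$q^2(p-\eta)$ are distributed in almost all intervals of length $H$. For
$r\le R$ and $a,b$ coprime to $r$, let
\[
\Psi(n;r,a,b)=\sum_{\substack{q\equiv a,\ p\equiv b\ (\mathrm{mod}\ r)\\
H<n-q^2(p-\eta)\le2H}}(\log p)(\log q).
\]
We shall use two known estimates. First, for each fixed $B>0$,
\begin{equation}\label{eq:VK}
\sum_{\substack{\ell\le y\\ \ell\equiv a\ (\mathrm{mod}\ r)}}
\ell^{-i\xi}\log\ell
=\frac{y^{1-i\xi}}{\varphi(r)(1-i\xi)}
+O_B\Bigl(\frac y{(\log y)^B}\Bigr),
\end{equation}
uniformly for $r\le(\log y)^B$, $(a,r)=1$, and real $\xi$ with
$|\xi|\le y^B$. This is a standard consequence of Siegel's theorem and the
Vinogradov--Korobov zero-free region for Dirichlet $L$-functions; see
\cite[Ch.~9]{Mon} and \cite[Section 2]{MRT}. Second, by the mean value
theorem for Dirichlet polynomials \cite[Ch.~7]{Mon}, for any real $\xi_0$
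and complex numbers $z_m$,
\begin{equation}\label{eq:mean}
\int_{\xi_0}^{\xi_0+Q}\Bigl|\sum_{m\le3Q}z_mm^{-i\xi}\Bigr|^2d\xi
\ll Q\sum_{m\le3Q}|z_m|^2.
\end{equation}

\begin{lemma}\label{lem:short}
Uniformly for $r\le R$ and $a,b$ coprime to $r$,
\[
\sum_{x<n\le2x}\Bigl|\Psi(n;r,a,b)-\frac H{2Q\varphi(r)^2}\Bigr|
\ll\frac{xH}{Q\Delta}.
\]
\end{lemma}

\begin{proof}
In this proof the sums are restricted to $q\equiv a$ and $p\equiv b$ modulo
$r$. For $y>0$ let
\[
G(y)=Q\sum_{y<q^2p\le ye^{1/Q}}\frac{(\log p)(\log q)}{q^2p},\qquad
G_0(y)=\frac Q{\varphi(r)^2}\iint_{y<v^2w\le ye^{1/Q}}\frac{dv\,dw}{v^2w},
\]
where $Q<v\le2Q$ and $Q/5<w\le3Q$. If $x-3H\le y\le2x$, the restriction on
the size of $w$ is automatically satisfied, and so
\begin{equation}\label{eq:G0}
G_0(y)=\frac1{\varphi(r)^2}\int_Q^{2Q}\frac{dv}{v^2}
=\frac1{2Q\varphi(r)^2}.
\end{equation}

The Fourier transform of $z\mapsto G(e^z)$ is $X(\xi)Y(\xi)K(\xi)$, where
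\[
X(\xi)=\sum_q\frac{\log q}{q^{2+2i\xi}},\qquad
Y(\xi)=\sum_p\frac{\log p}{p^{1+i\xi}},\qquad
K(\xi)=Q\int_0^{1/Q}e^{i\xi s}\,ds.
\]
That of $z\mapsto G_0(e^z)$ is $X_0(\xi)Y_0(\xi)K(\xi)$, where
\[
X_0(\xi)=\frac1{\varphi(r)}\int_Q^{2Q}\frac{dv}{v^{2+2i\xi}},\qquad
Y_0(\xi)=\frac1{\varphi(r)}\int_{Q/5}^{3Q}\frac{dw}{w^{1+i\xi}}.
\]
We have $|K(\xi)|\le\min\{1,2Q/|\xi|\}$ and
$X_0(\xi)\ll Q^{-1}(1+|\xi|)^{-1}$. Using \eqref{eq:mean} on consecutive
intervals of length $Q$, we find that
\[
\int_{-\infty}^\infty|YK|^2\,d\xi\ll L,\qquad
\int_{-\infty}^\infty|X_0K|^2\,d\xi\ll Q^{-2}.
\]
Since $\Delta$ is a fixed power of $L$, it follows from \eqref{eq:VK} and
partial summation that
\[
X-X_0\ll\frac1{Q\Delta L},\qquad Y-Y_0\ll\frac1{\Delta L}
\qquad(|\xi|\le Q^3).
\]
In this range we write $XY-X_0Y_0=(X-X_0)Y+X_0(Y-Y_0)$. For $|\xi|>Q^3$ we
use the trivial bound $XY-X_0Y_0\ll1/Q$, noting that the integral of $|K|^2$
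over such $\xi$ is $O(1/Q)$. Plancherel's theorem now gives
\[
\int_0^\infty|G(y)-G_0(y)|^2\,\frac{dy}y\ll\frac1{(Q\Delta)^2},
\]
and hence, by Cauchy's inequality,
\begin{equation}\label{eq:L1}
\int_{x-3H}^{2x}|G(y)-G_0(y)|\,dy\ll\frac x{Q\Delta}.
\end{equation}

The term of $G$ belonging to $p,q$ is supported on an interval of length at
most $12Q^2$ with right endpoint $q^2p$. Its integral is
$\kappa(\log p)(\log q)$, where $\kappa=Q(1-e^{-1/Q})=1+O(1/Q)$. Since
$0\le\eta q^2\le4Q^2$, we deduce that
\[
\int_{n-2H+12Q^2}^{n-H-12Q^2}G(y)\,dy\le\kappa\,\Psi(n;r,a,b)
\le\int_{n-2H-12Q^2}^{n-H+12Q^2}G(y)\,dy.
\]
So by \eqref{eq:G0}, for $x<n\le2x$,
\[
\Psi(n;r,a,b)-\frac H{2Q\varphi(r)^2}
\ll Q+\int_{n-3H}^n|G(y)-G_0(y)|\,dy.
\]
We sum this over $n$, using \eqref{eq:L1} and $Q=H/(Q\Delta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rep}]
Let $n\in(x,2x]$ with $n\equiv\eta\pmod2$. If each representation of $n$ is
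given the weight $(\log p)(\log q)(\log u)$, the total weight is
$M(n)+D(n)$, where
\[
M(n)=\sum_{r\le R}\frac{\mu(r)}{\varphi(r)}
\sum_{a,b}c_r\bigl(n-a^2(b-\eta)\bigr)\Psi(n;r,a,b)
\]
and $a,b$ run over the reduced residues modulo $r$. Put
\[
\sigma(r,n)=\frac{\mu(r)}{\varphi(r)^3}
\sum_{a,b}c_r\bigl(n-a^2(b-\eta)\bigr).
\]
There are at most $R^3$ triples $r,a,b$, and $|c_r|\le\varphi(r)$. So Lemma
\ref{lem:short} gives
\begin{equation}\label{eq:M}
\sum_n\Bigl|M(n)-\frac H{2Q}\sum_{r\le R}\sigma(r,n)\Bigr|\ll\frac{xH}{QR}.
\end{equation}

By the Chinese remainder theorem, $\sigma(r,n)$ is multiplicative in $r$,
and it is supported on the squarefree numbers. For a prime $\ell$, the sum
of $c_\ell$ over all residues is $0$, so that
\[
\sigma(\ell,n)=\frac1{(\ell-1)^3}\sum_{a=1}^{\ell-1}c_\ell(n+\eta a^2).
\]
Thus $\sigma(2,n)=1$, and $\sigma(\ell,n)\ge-(\ell-1)^{-2}$ for all $\ell$.
Also,
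\[
|\sigma(\ell,n)|\le\frac{2(\ell,n)}{(\ell-1)^2}.
\]
This is clear when $\eta=0$, and when $\eta=1$ it holds because at most two
values of $a$ have $\ell\mid n+a^2$. Hence the series below converges
absolutely, and
\[
\sum_{r\ge1}\sigma(r,n)=\prod_\ell\bigl(1+\sigma(\ell,n)\bigr)
\ge2\prod_{m\ge2}\Bigl(1-\frac1{m^2}\Bigr)=1.
\]
With $d(r)$ the number of divisors of $r$, we have
$\sum_{n\le2x}(r,n)\le2x\,d(r)$, and so
\begin{equation}\label{eq:tail}
\sum_n\sum_{r>R}|\sigma(r,n)|
\le2x\sum_{r>R}\frac{d(r)^2}{\varphi(r)^2}\ll xR^{-1/2}.
\end{equation}

By \eqref{eq:tail}, \eqref{eq:M}, and Lemma \ref{lem:variance}, all but
$O(xL^{-A})$ of our numbers $n$ satisfy
\[
\sum_{r\le R}\sigma(r,n)\ge\frac34,\qquad
\Bigl|M(n)-\frac H{2Q}\sum_{r\le R}\sigma(r,n)\Bigr|\le\frac H{8Q},\qquad
|D(n)|\le\frac H{8Q}.
\]
For such $n$ we have $M(n)+D(n)\ge H/(8Q)>0$, so there is a representation.
\end{proof}

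\begin{proof}[Proof of Theorem \ref{th:main}]
Let $k=\lfloor Q/(160\Delta)\rfloor$, and suppose that $n=q^2(p-\eta)+u$ is
a representation as in Proposition \ref{prop:rep}. Then $q\ge2k$ and
\[
2q^2\le8Q^2\le u\le2\Delta Q^2\le\frac{Q^3}{80k}\le\frac{pq^2}{16k}.
\]
By Corollary \ref{cor:hole}, $N(n)\ge k-2$. Since $\Delta=L^{8A+96}$, this
exceeds $n^{1/3}/(\log n)^{8A+100}$ when $x$ is large. Using both values of
$\eta$, we see that there are $O(xL^{-A})$ exceptions in $(x,2x]$. The
theorem follows on summing over dyadic intervals.
\end{proof}

\section{The remaining orders}

The exceptional set in Theorem \ref{th:main} comes entirely from Proposition
\ref{prop:rep}. Its proof shows that there is no local obstruction, and we
expect the following.

\begin{conjecture}\label{conj}
For each fixed $A$ and all large $x$, Proposition \ref{prop:rep} holds with
no exceptions.
\end{conjecture}

This would give the bound of Theorem \ref{th:main} for every large $n$. The
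difficulty is that for a given $n$, one must find a prime among only
$n^{1/3+o(1)}$ numbers of size $n^{2/3+o(1)}$, and we have not been able to
do so. Going beyond the exponent $1/3$ would call for a different
construction, since in Theorem \ref{th:hole} both $p$ and $q$ exceed $k$.

\end{document}
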